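\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sF}{\mathscr F}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\newcommand{\tExt}{\widehat{\Ext}{}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
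\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\begin{document}

\title{Grothendieck--Lefschetz for Cohen--Macaulay bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buchweitz, Greuel, and Schreyer conjectured a higher rank form of the
Grothendieck--Lefschetz theorem: over an isolated hypersurface singularity, the rank of a
nonfree maximal Cohen--Macaulay module grows exponentially with the dimension. The
classical general bound is linear. We prove a superpolynomial bound, which also holds for
complete intersections: in dimension $d$ and codimension $c$, a nonfree maximal
Cohen--Macaulay module that is locally free on the punctured spectrum has rank at least
$\exp(\sqrt d)/d^{3c+9}$. We make no assumption on the characteristic or on the equations.
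A splitting criterion for bundles on projective complete intersections follows.
\end{abstract}

\maketitle
\tableofcontents

\section{The conjecture of Buchweitz, Greuel, and Schreyer}

\begin{pp}[Grothendieck--Lefschetz in higher rank]
Let $R$ be a local complete intersection of dimension $d$ with punctured spectrum $U_R$.
Grothendieck proved that $\Pic(U_R)=0$ as soon as $d\ge 4$ \cite[XI, 3.13]{SGA2}. In
higher rank one needs a further hypothesis. \v{C}esnavi\v{c}ius \cite{Ces20}, confirming
a conjecture of Dao, showed that it suffices for the endomorphism module of the bundle to
have depth $\ge 4$. The classical hypothesis on the bundle itself is the vanishing of its
intermediate cohomology. We therefore call a maximal Cohen--Macaulay $R$-module that is
locally free of constant rank on $U_R$ a \emph{Cohen--Macaulay bundle}.

Nonfree Cohen--Macaulay bundles exist whenever $R$ is singular and $d\ge2$, and the
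question is how small their rank can be. For an isolated hypersurface singularity,
Buchweitz, Greuel, and Schreyer \cite[Conjecture A]{BGS87} conjectured that
\begin{equation}\label{BGS}
\text{every nonfree Cohen--Macaulay bundle has rank}\ \ge\ 2^{\lfloor (d-2)/2\rfloor}.
\end{equation}
For $d=4$, this follows from Grothendieck's theorem. Bruns \cite{Bru81} proved the linear
bound $(d-1)/2$ for hypersurfaces, and we are not aware of a published superlinear bound
that holds for all of them. Our main result is a superpolynomial one.
\end{pp}

\begin{thm}[Theorem \ref{main}]\label{main-ann}
Let $R$ be a local complete intersection of dimension $d\ge 2$ and codimension $c$.
Every nonfree Cohen--Macaulay bundle $M$ over $R$ satisfies
\[
\rk(M)\ \ge\ \frac{\exp(\sqrt d)}{d^{\,3c+9}}.
\]
\end{thm}

Thus, in any fixed codimension, Cohen--Macaulay bundles of rank $r$ are free once the
dimension exceeds $(1+o(1))(\log r)^2$. For hypersurfaces, this replaces Bruns's threshold
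$2r+1$. The ring $R$ need not be graded or reduced, and it need not contain a field.

\begin{thm}[Theorem \ref{global}]
Let $X$ be a complete intersection of dimension $d-1\ge 1$ and codimension $c$ in a
projective space over a field. A vector bundle $\sV$ on $X$ of rank
$<\exp(\sqrt d)/d^{3c+9}$ is a sum of line bundles $\sO_X(a)$ if and only if
$H^i(X,\sV(j))=0$ for all $0<i<\dim X$ and $j\in\bZ$.
\end{thm}

\begin{rem}
We do not prove \eqref{BGS}: our exponent is $\sqrt d$, while the conjectured one is
linear in $d$. Moreover, our bound is of interest only in large dimension. For $c=1$, for
instance, it exceeds that of Bruns when $d\ge 16000$.
\end{rem}

\begin{pp}[The method of proof]
The rank does not bound the number of generators of $M$, so we cannot work with the size
of a resolution or of a matrix factorization. Instead, we restrict $M$ to a section of
$\Spec(R)$ of dimension $c+3$ and estimate the lengths of its self-extension modules there
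in two ways. In \S\ref{upper}, we bound them from above in terms of $\rk(M)^2$ and the
multiplicity of an ideal that annihilates them. The multiplicity of $R$ does not enter,
because we first perturb the equations of $R$ and deform $M$ along with them. In
\S\ref{lower}, we bound the same lengths from below, after a Frobenius pullback and for a
carefully chosen annihilating ideal. The factor $\exp(2\sqrt d)$ arises there as the value
of a Chebyshev polynomial just outside $[-1,1]$.

Several ingredients are borrowed. The use of depth conditions and deformation theory to
change the equations follows \cite{Ces20}, and Lemma \ref{perturb} is a lifting argument in
the style of Elkik \cite{Elk73}. Pairing complexes with supernatural bundles is due to
Eisenbud and Schreyer \cite{ES09}. Their theory was combined with Frobenius in
\cite{IMW22} and applied to rank bounds in \cite{Zol17}. Lemma \ref{orth} is a local
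version of the orthogonality estimate of \cite{BDPP13}, and Lemma \ref{skoda} is a derived
Brian\c{c}on--Skoda theorem in the spirit of \cite{MMRS25}. For a related extremal use of
Chebyshev polynomials, see \cite{BEK99}.
\end{pp}

\begin{pp}[Previously known cases]
The conjecture \eqref{BGS} holds for quadrics and simple singularities by Kn\"orrer
periodicity \cite{Kno87}. In the graded setting, Tripathi and Ravindra--Tripathi settled it
for ranks $\le 3$ \cite{Tri17,RT22}, and Erman \cite{Erm21} proved it for polynomials that
are generic among those of a given degree and strength, in sufficiently many variables.
See \cite{BW24} for a recent account. In higher codimension, Biswas and Ravindra
\cite{BR10} treated rank $2$ on general projective complete intersections of high
multidegree. Exponential bounds are known for the total rank of finite free resolutions
\cite{Wal17} and, in characteristic $2$, of differential modules with a finite flag
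\cite{Van26}. These results do not apply to the infinite resolutions that occur here.
\end{pp}

\begin{pp}[Notation and conventions]
Local rings are Noetherian. Such a ring is a \emph{complete intersection} if its completion
is cut out of a regular local ring by a regular sequence. Its \emph{codimension} is its
embedding dimension minus its dimension, which is the least length of such a sequence. We
write $\ell$ for length, $e(I)$ for the Hilbert--Samuel multiplicity, and $\log$ for the
natural logarithm. The Chebyshev polynomial $T_j$ is defined by
$T_j(\cos\vartheta)=\cos(j\vartheta)$. It has $j$ distinct roots in $(-1,1)$, satisfies
$|T_j|\le 1$ on $[-1,1]$, and is nondecreasing on $[1,\infty)$. Since
$2T_j(z)\ge(z+\sqrt{z^2-1})^j$ for $z\ge 1$, we have
\begin{equation}\label{cheb}
T_j(1+2u)\ \ge\ \tfrac12(1+2\sqrt u)^j\ \ge\ \tfrac12\exp(2j\sqrt u-2ju)
\qquad\text{for } u\ge0.
\end{equation}
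\end{pp}

\section{An upper bound for self-extensions in terms of the rank}\label{upper}

The goal of this section is Proposition \ref{up}. We begin with the facts about Tate
cohomology that it requires.

\begin{pp}[Tate cohomology]\label{tate}
Let $R$ be a complete Gorenstein local ring and let $M$ be a maximal Cohen--Macaulay
$R$-module. Choose a complete resolution $F$ of $M$, that is, an acyclic complex of finite
free modules with $M=\operatorname{Coker}(F_1\to F_0)$. Following \cite{Buc21}, set
\[
\tExt^i_R(M,N):=H^i(\Hom_R(F,N))\qquad\text{and}\qquad E^i(M):=\tExt^i_R(M,M).
\]
For $i\ge 1$ these are the usual $\Ext$ modules, and $E^0(M)$ is the quotient of
$\End_R(M)$ by the maps that factor through a free module. The support of $E^0(M)$ is the
nonfree locus of $M$, and its annihilator kills every $\tExt^i_R(M,N)$. The natural map
from the differential graded algebra $\Hom_R(F,F)$ to $\Hom_R(F,M)$ is a
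quasi-isomorphism. If $M$ is locally free on $U_R$, then Auslander duality
\cite[3.10]{Yos90} gives
\begin{equation}\label{dual}
\ell(E^{-i}(M))=\ell(E^{\dim(R)-1+i}(M))\qquad\text{for all } i\in\bZ.
\end{equation}

Let $a\in\fm_R$ be a nonzerodivisor. Then $F/aF$ is a complete resolution of $M/aM$, so
\begin{equation}\label{bc}
\tExt^i_{R/aR}(M/aM,N)\cong\tExt^i_R(M,N)\qquad\text{for every $R/aR$-module } N.
\end{equation}
If, in addition, $aE^0(M)=0$, then for $l\ge 1$ there are exact sequences
\begin{equation}\label{ses}
0\to E^i(M)\to \tExt^i_R(M,M/a^lM)\to E^{i+1}(M)\to 0.
\end{equation}
The projection $M/a^{l+1}M\to M/a^lM$ induces the identity on the left term and
multiplication by $a$, which is zero, on the right term. Consequently,
\begin{equation}\label{image}
E^i(M)=\operatorname{Im}\bigl(\tExt^i_R(M,M/a^{l+1}M)\to\tExt^i_R(M,M/a^lM)\bigr).
\end{equation}
\end{pp}

The next lemma lets us change the equations of $R$ while keeping the rank and the
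self-extensions.

\begin{lemma}\label{perturb}
Let $R$ and $R'$ be Gorenstein quotients of dimension $\ge 2$ of a complete local ring
$Q$. Let $a\in\fm_Q$ be a nonzerodivisor on both, and suppose that $R/a^4R=R'/a^4R'$ as
quotients of $Q$. For every Cohen--Macaulay bundle $M$ over $R$ with $aE^0(M)=0$, there is
a Cohen--Macaulay bundle $M'$ over $R'$ of the same rank such that $E^i(M')\cong E^i(M)$
as $Q$-modules for all $i$.
\end{lemma}

\begin{proof}
Set $R_j:=R'/a^jR'$. We say that a finite $R_j$-module $N$ has \emph{level $j$} if
$a^i\colon N/aN\to a^iN/a^{i+1}N$ is bijective for $0\le i<j$. The kernel of $a^i$ on such
an $N$ is $a^{j-i}N$, so $\Tor^{R_j}_{>0}(N,R_i)=0$ for $i\le j$. Starting from
$N_4:=M/a^4M$, we will construct modules $N_j$ of level $j$ with
$N_{j+1}/a^{j-1}N_{j+1}\cong N_j/a^{j-1}N_j$.

Given $N_j$ with $j\ge4$, set $N:=N_j/a^{j-1}N_j$, so that $N/a^3N\cong M/a^3M$. For every
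$R_3$-module $L$, the vanishing of $\Tor$ gives
\[
\Ext^2_{R_{j-1}}(N,L)\cong\Ext^2_{R_3}(M/a^3M,L)\cong\Ext^2_R(M,L).
\]
The kernel of $R_{j+2}\to R_{j-1}$ has square zero and is isomorphic to $R_3$. Obstruction
theory \cite[IV, 3.1.5]{Ill71} therefore supplies a class $o_3\in\Ext^2_R(M,M/a^3M)$ with
the following property. For $1\le l\le3$, its image $o_l\in\Ext^2_R(M,M/a^lM)$ vanishes if
and only if there is an extension of $R_{j+2}$-modules
\[
0\to N/a^lN\to N'\to N\to 0
\]
in which multiplication by $a^{j-1}$ induces the projection $N\to N/a^lN$. Such an $N'$ is
the same thing as a lift of $N$ of level $j-1+l$. The module $N_j$ shows that $o_1=0$.
Since $o_2$ is the image of $o_3$, it lies in $E^2(M)$ by \eqref{image}, and this
submodule maps injectively to $\Ext^2_R(M,M/aM)$. Hence $o_2=0$, and $N_{j+1}$ exists.

The limit $M':=\varprojlim_j N_j/a^{j-1}N_j$ is a finite $R'$-module on which $a$ is a
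nonzerodivisor, and $M'/a^3M'\cong M/a^3M$. In particular, $M'$ is maximal
Cohen--Macaulay. By \eqref{bc},
\[
E^0(M')/a^2E^0(M')\hookrightarrow\tExt^0_{R'}(M',M'/a^2M')\cong\tExt^0_R(M,M/a^2M).
\]
The last module is killed by $a$, so $aE^0(M')=a^2E^0(M')$, and Nakayama's lemma gives
$aE^0(M')=0$. Now \eqref{bc} and \eqref{image} with $l=1$ give $E^i(M')\cong E^i(M)$. Thus
$E^0(M')$ has finite length, and $M'$ is locally free on the connected scheme $U_{R'}$.
Its rank may be computed on the nonempty subscheme $U_{R_1}$, where it equals that of $M$.
\end{proof}

\begin{prop}\label{up}
Let $c\ge1$, let $Q$ be a complete Gorenstein local ring of dimension $2c+3$ with an
infinite coefficient field $\kappa$, and let $R=Q/(f_1,\dots,f_c)$ for a regular sequence
$f_1,\dots,f_c$. Let $M$ be a Cohen--Macaulay bundle of rank $r$ over $R$ that has finite
projective dimension over $Q$. If an $\fm_Q$-primary ideal $I\subset Q$ kills $E^0(M)$,
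then
\[
\ell(E^i(M))\ \le\ (8i)^c\,r^2\,e(I)\qquad\text{for all } i\ge 1.
\]
\end{prop}

The point is that $e(I)$ is computed in $Q$. The multiplicity of $IR$ can be arbitrarily
larger.

\begin{proof}
Set $B:=4^cr^2e(I)$. We first show that
\begin{equation}\label{low-deg}
\ell(E^i(M))\le B\qquad\text{for } 0\le i\le c+2.
\end{equation}
General elements $a_1,\dots,a_c,g_1,\dots,g_{c+3}$ of $I$ generate a reduction of $I$, and
$a_1,\dots,a_c$ is then $R$-regular. For $\mu\in\kappa$, consider the ideal
\[
(a_1^4+\mu f_1,\ \dots,\ a_c^4+\mu f_c,\ g_1,\dots,g_{c+3})\subset Q.
\]
For $\mu=0$ its colength is $4^ce(I)$. By upper semicontinuity, applied modulo a large
power of $\fm_Q$, its colength is at most $4^ce(I)$ for some $\mu\ne0$. We replace $f_j$ by
$f_j+\mu^{-1}a_j^4$ for one $j$ at a time. This does not change the ideal
$(f_1,\dots,f_c,a_1,\dots,a_c)$ of height $2c$, so these $2c$ elements remain a regular
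sequence and Lemma \ref{perturb} applies at each step. We obtain a Cohen--Macaulay bundle
$M'$ of rank $r$ over a Gorenstein ring $R'$ of dimension $c+3$ with
\[
E^i(M')\cong E^i(M)\qquad\text{and}\qquad \ell(R'/(g_1,\dots,g_{c+3}))\le4^ce(I).
\]
Let $R''$ and $M''$ be the quotients of $R'$ and $M'$ by $g_1,\dots,g_{c+2}$. Each $g_j$
kills $E^0$ of $M'$ and of its successive quotients, so \eqref{bc} and \eqref{ses} give
\[
\ell(E^0(M''))=\sum_{i=0}^{c+2}\binom{c+2}{i}\,\ell(E^i(M)).
\]
The module $\End_{R''}(M'')$ is maximal Cohen--Macaulay and generically free of rank $r^2$
over the one-dimensional ring $R''$. Its quotient by $g_{c+3}$ therefore has length
$r^2\ell(R''/g_{c+3}R'')\le B$. This quotient surjects onto $E^0(M'')$, which proves
\eqref{low-deg}.

We return to the original $f_j$ and $M$. Set $Q_j:=Q/(f_1,\dots,f_j)$ and
$\varepsilon_j(i):=\ell(\Ext^i_{Q_j}(M,M))\in[0,\infty]$. The change of rings sequence
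\[
\Ext^{i-2}_{Q_j}(M,M)\to\Ext^{i}_{Q_j}(M,M)\to\Ext^i_{Q_{j-1}}(M,M)\to\Ext^{i-1}_{Q_j}(M,M)
\]
gives
\[
\varepsilon_{j-1}(i)\le\varepsilon_j(i)+\varepsilon_j(i-1)\qquad\text{and}\qquad
\varepsilon_j(i)\le\varepsilon_j(i-2)+\varepsilon_{j-1}(i).
\]
By the first inequality and \eqref{low-deg}, we have $\varepsilon_j(i)\le2^cB$ for all $j$
when $i\in\{c+1,c+2\}$. By the Auslander--Buchsbaum formula, $\varepsilon_0(i)=0$ for
$i>c$. Since $(i-2)^j+i^{j-1}\le i^j$ for $j\ge1$, the second inequality and induction on
$j$ and $i$ give $\varepsilon_j(i)\le2^cB\,i^j$ for all $i>c$. The case $j=c$, together
with \eqref{low-deg}, is the claim.
\end{proof}

\section{A lower bound in positive characteristic}\label{lower}

Throughout this section, $\kappa$ is an algebraically closed field of characteristic $p>0$
and $(S,\fm)$ is the ring $\kappa[[x_1,\dots,x_n]]$ with $n\ge2$. We fix a differential
graded $S$-algebra $A$, possibly unbounded and noncommutative, such that $H^0(A)\ne0$ and
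every $H^i(A)$ has finite length. For a power $q$ of $p$, we let $A_q$ be the base change
of $A$ along the finite flat map $S\to S$, $s\mapsto s^q$.

By a \emph{valuation} we mean a $\bZ$-valued divisorial valuation $v$ of
$\operatorname{Frac}(S)$ centered at $\fm$, and we write $\sO_v$ for its ring. We set
\[
\delta(v):=\text{the length of the $\sO_v$-submodule of $H^0(A\Lt_S\sO_v)$ generated by } 1.
\]
We will find an ideal that approximates the function $\delta$, show that a small power of
it kills $A$, and play this against the fact that elements of valuation $<\delta(v)$ do
not.

\begin{lemma}\label{minors}
There are ideals $\fb\subset\fc\subset S$, with $\fb$ primary to $\fm$, such that
\begin{enumerate}
\item[(a)] $\delta(v)=v(\fb)-v(\fc)\ge1$ for every $v$, and the function attached to $A_q$
is $q\delta$;
\item[(b)] if $S\subset B$ is a local domain with $\fb B=(b)$ and $\fc B=(b')$, then
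$(b/b')^q$ kills $1\in H^0(A_q\Lt_SB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S$ has global dimension $n$, replacing $A$ by its truncation $\tau^{[0,n+1]}A$ does
not change $H^0(A\Lt_SN)$ for any $S$-module $N$. Represent this truncation by a bounded
complex $G$ of finite free modules, and represent $1$ by a cocycle $\eta\in G^0$. The
complex $G$ is locally split exact on $U_S$. Hence the matrix
$\partial\colon G^{-1}\to G^0$ and the augmented matrix $(\partial\,|\,\eta)$ have the same
constant rank $\rho$ there. Let $\fb$ and $\fc$ be their ideals of $\rho\times\rho$ minors.
Both contain a power of $\fm$. Passing to $A_q$ raises all entries, and hence all minors,
to the $q$-th power, so we may assume that $q=1$.

For (b), we may take $b$ to be one of the minors. Cramer's rule gives
$b\eta\in\partial(\fc G^{-1})$, and we divide by $b'$. Over $\sO_v$, put $\partial$ in
Smith normal form, with nonzero diagonal entries of valuations $n_1,\dots,n_\rho$. If
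$\eta_i$ are the coordinates of $\eta$, then both $\delta(v)$ and $v(\fb)-v(\fc)$ equal
$\max(0,\max_{i\le\rho}(n_i-v(\eta_i)))$.

Finally, for a complex $C$ and $x\in\fm$, the module $H^0(C)/xH^0(C)$ embeds into $H^0$ of
the cone of $x\colon C\to C$. Applying this with $x_1,\dots,x_n$ and using Nakayama's
lemma, we find that the ring $H^0(A\Lt_S\kappa)$ is nonzero. Thus $1$ is nonzero over the
residue field of $\sO_v$. It follows that $\delta(v)\ge1$ and $\fb\neq S$.
\end{proof}

\begin{pp}[Rees valuations and multiplicities]\label{rees}
We use the following standard facts about $\fm$-primary ideals $J$ and $I$ (see
\cite[Chapters 10, 11, 13, 17]{HS06} and \cite{Ree61}).
\begin{enumerate}
\item[(1)] There is a finite set $\Rees(J)$ of valuations such that the integral closure
$\overline{J^N}$ consists of those $g$ with $v(g)\ge Nv(J)$ for all $v\in\Rees(J)$. These
inequalities then hold for all $v$. For $a,b\ge1$, we have $\Rees(J^aI^b)=\Rees(JI)$.
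\item[(2)] If $y_1,\dots,y_n$ generate a reduction of $J$, then $S$ is free of rank $e(J)$
over $\kappa[[y_1,\dots,y_n]]$, and $\Rees(J)$ is the set of valuations that lie over the
order valuation $\ord$ of this subring. The ramification index of $v$ is $v(J)$. If $d_v$
denotes its residue degree, then the degree of the extension of completions is $d_vv(J)$,
and $\sum_v d_vv(J)=e(J)$.
\item[(3)] For $0\neq h\in S$, the multiplicity of $J$ on $S/hS$ in dimension $n-1$ is
$\sum_{v\in\Rees(J)}d_vv(h)$.
\item[(4)] We have $e(J^aI^b)=\sum_{i}\binom ni a^{n-i}b^ie_i(J,I)$. The mixed
multiplicities $e_i$ depend only on the integral closures and do not increase when the
ideals grow. Moreover, $e_0(J,I)=e(J)$ and $e_1(J,I)=\sum_{v\in\Rees(J)}d_vv(I)$.
\item[(5)] We have $\overline{J^{N+n}}\subset J^N$ (Brian\c{c}on--Skoda) and
$e(J)\le n!\,\ell(S/J)$ (Lech \cite{Lec60}).
\end{enumerate}
\end{pp}

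We call a pair $(J,\lambda)$, with $J$ an $\fm$-primary ideal and $\lambda\in\mathbb Q_{>0}$,
\emph{admissible} if $\lambda v(J)\ge\delta(v)$ for every valuation $v$. For instance,
$(\fb,1)$ is admissible.

\begin{lemma}\label{orth}
For every $\epsilon>0$, there is an admissible pair $(J,\lambda)$ for which the set
\[
\Sigma:=\{v\in\Rees(J)\ :\ \delta(v)\ge(1-\epsilon)\lambda v(J)\}
\qquad\text{satisfies}\qquad \sum_{v\in\Sigma}d_vv(J)\ge \frac{e(J)}2.
\]
\end{lemma}

\begin{proof}
Let $V$ be the infimum of $\lambda^ne(J)$ over the admissible pairs. Admissibility at the
$\fm$-adic valuation gives $J\subset\fm^{\lceil1/\lambda\rceil}$, so $V\ge1$. If
$\lambda=a/b$, then replacing $(J,\lambda)$ by $(J^a+\fb^b,1/b)$ preserves admissibility
and does not increase $\lambda^ne(J)$. We may therefore approach $V$ by pairs with
$\lambda v(J)\le v(\fb)$ for all $v$. For such a pair,
$\lambda^{n-i}e_i(J,\fb)\le e(\fb)$ by \S\ref{rees}\,(4). Set
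\[
\theta:=\frac1{\lambda e(J)}\sum_{v\in\Rees(J)}d_v\delta(v)\ \in[0,1].
\]
This is the mean of the numbers $\delta(v)/(\lambda v(J))\le1$ with weights $d_vv(J)$. The
conclusion holds once $\theta\ge1-\epsilon/2$, so it suffices to show that $\theta\to1$ as
$\lambda^ne(J)\to V$.

Fix a rational $s\in(0,1)$ and an $h\in\fc$ with $v(h)=v(\fc)$ for all $v\in\Rees(J\fb)$.
For a sufficiently divisible integer $N$, set
\[
I:=J^{N(1-s)\lambda}\,\fb^{Ns}\qquad\text{and}\qquad J':=(\overline I:h^{Ns}).
\]
By \S\ref{rees}\,(1), we have $J'\fc^{Ns}\subset\overline I$. Hence, for every valuation
$v$,
\[
v(J')\ \ge\ N(1-s)\lambda v(J)+Ns\,\delta(v)\ \ge\ N\delta(v).
\]
Thus $(J',1/N)$ is admissible and $J'\subset\overline{J^{N(1-s)\lambda}}$. Filtering
$S/\overline I$ by the powers of $h$ gives
\[
\ell(S/J')=\ell(S/\overline I)-\sum_{i=0}^{Ns-1}\ell\bigl(S/((\overline I:h^i)+hS)\bigr)
\ \le\ \ell(S/I)-Ns\,\ell\bigl(S/(J^{N(1-s)\lambda-n}+hS)\bigr).
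\]
By Lech's inequality, $V\le n!\,\ell(S/J')/N^n$. Letting $N\to\infty$ and using
\S\ref{rees}\,(3) and (4), we obtain
\begin{align*}
V&\le\sum_{i=0}^n\binom ni((1-s)\lambda)^{n-i}s^ie_i(J,\fb)
-ns((1-s)\lambda)^{n-1}\sum_{v\in\Rees(J)}d_vv(\fc)\\
&\le\lambda^ne(J)\bigl((1-s)^n+ns(1-s)^{n-1}\theta\bigr)+2^ns^2e(\fb)\\
&\le\lambda^ne(J)\bigl(1-ns(1-s)^{n-1}(1-\theta)\bigr)+2^ns^2e(\fb).
\end{align*}
As $\lambda^ne(J)\to V$, this gives
$\limsup(1-\theta)\le 2^ns\,e(\fb)/(nV(1-s)^{n-1})$. It remains to let $s\to0$.
\end{proof}

\begin{lemma}\label{skoda}
If $(J,\lambda)$ is admissible and $t\ge\lambda q$ is an integer, then the unit
$S\to A_q$ factors through $S/J^{nt}$ in the derived category $D(S)$.
\end{lemma}

\begin{proof}
Let $Y$ be the normalized blowup of $\Spec(S)$ along $J\fb\fc$, let $A_Y$ be the derived
pullback of $A_q$, and set $\sL:=J^t\sO_Y$. Since $Y$ is normal, admissibility gives
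$\sL\subset(\fb\sO_Y)^q(\fc\sO_Y)^{-q}$. The composite $\sL\to\sO_Y\to A_Y$ is a class
$\gamma\in H^0(Y,A_Y\otimes\sL^{-1})$. By Lemma \ref{minors}\,(b), it vanishes at every
local ring of $Y$, and hence on every affine open.

The closed fiber of the projective $S$-scheme $Y$ has dimension $n-1$. Thus a power of an
ample line bundle has $n$ sections without common zeros, and $Y$ is a union of $n$ affine
opens. The class $\gamma$ lifts to cohomology with supports in the complement of each of
them. These complements have empty intersection, so the cup product
$\gamma^n\in H^0(Y,A_Y\otimes\sL^{-n})$ vanishes. This product is the composite
$\sL^n\to\sO_Y\to A_Y$. Taking derived global sections, we find that
\[
J^{nt}\to S\to A_q\to A_q\Lt_S R\Gamma(Y,\sO_Y)
\]
is zero. By the derived direct summand theorem \cite[Theorem 1.2]{Bha18}, the map
$S\to R\Gamma(Y,\sO_Y)$ splits in $D(S)$ for every proper surjective $Y$ over a regular
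$S$. Hence $J^{nt}\to A_q$ is zero as well.
\end{proof}

\begin{prop}\label{low}
Let $0<\epsilon<1$, let $(J,\lambda)$ be as in Lemma \ref{orth}, and let $y_1,\dots,y_n$
generate a reduction of $J$. Write $n=m+k$ with $m\ge2$ and $k\ge0$, and set
\[
t:=\lceil\lambda q\rceil\qquad\text{and}\qquad
h_q:=\max_{1\le i\le m}\ell\bigl(H^{-i}(A_q\Lt_SS/(y_1,\dots,y_m))\bigr).
\]
Then
\[
\liminf_{q\to\infty}\frac{h_q}{e(J)\,t^k}\ \ge\ \frac{\Theta}{2n},\qquad\text{where}\quad
\Theta:=\int_0^{1-\epsilon}T_{m-1}\Bigl(1+\frac{2x}n\Bigr)\frac{(1-\epsilon-x)^k}{k!}\,dx.
\]
\end{prop}

\begin{proof}
Set $P:=\kappa[y_1,\dots,y_m]$, $\fn:=(y_1,\dots,y_m)\subset P$, and $\tau:=nt+m$. The ring
$S$ is flat over $P$. All asymptotic statements refer to $q\to\infty$.

\emph{Step 1: a supernatural bundle.}
By \cite[Theorem 6.1]{ES09}, for any integers $z_1>\dots>z_{m-1}$, there is a nonzero
vector bundle $\sF$ on $\bP^{m-1}_\kappa=\operatorname{Proj}(P)$ whose Hilbert polynomial
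has the roots $z_i$ and each of whose twists $\sF(j)$ has at most one nonzero cohomology
group. For $j>z_1$, that group is $H^0$. We take $z_i:=\lfloor\tau(1+\xi_i)/2\rfloor$,
where the $\xi_i$ are the roots of $T_{m-1}$. These integers are $<\tau$, and they are
distinct for large $q$. There is then a real number $\Lambda=\Lambda(q)>0$ such that
\begin{equation}\label{hilb}
\chi(\sF(j))=\Lambda\cdot\bigl(T_{m-1}(2j/\tau-1)+o(1)\bigr)
\qquad\text{uniformly for } 0\le j\le2\tau.
\end{equation}
Let $C$ be the direct sum over $j\ge0$ of the \v{C}ech complexes of the $\sF(j)$ for the
standard affine cover. It is a bounded complex of graded $P$-modules. Its part
$C_{\ge\tau}$ is quasi-isomorphic to the module
$\Gamma:=\bigoplus_{j\ge\tau}H^0(\sF(j))$. The cohomology of $X:=C/C_{\ge\tau}$ lies in
degrees $0,\dots,m-1$, and by \eqref{hilb} its total length is at most
$(1+o(1))\Lambda\tau$. We will estimate in two ways the dimension of the image of the
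$S$-linear map
\[
\alpha\colon\Gamma\otimes_PS\to H^0(\Gamma\Lt_PA_q)
\]
induced by the unit.

\emph{Step 2: the image is small.}
The generators of the minimal graded free resolution $G$ of $P/\fn^{nt}$ have degrees
$<\tau$. For $j\ge\tau$, the degree $j$ part of $C\otimes_PG$ is therefore the \v{C}ech
complex of the acyclic complex of sheaves $\sF(j)\otimes\widetilde G$, so it is acyclic.
Thus $\Gamma\to H^0(C\Lt_PP/\fn^{nt})$ is zero. By Lemma \ref{skoda}, the unit $P\to A_q$
factors through $P/\fn^{nt}$ in $D(P)$, so $\Gamma\to H^0(C\Lt_PA_q)$ is zero. By
$S$-linearity and the exact sequence
\[
H^{-1}(X\Lt_PA_q)\to H^0(\Gamma\Lt_PA_q)\to H^0(C\Lt_PA_q),
\]
the image of $\alpha$ lies in the image of the first term. The complex $X$ is a successive
extension of at most $(1+o(1))\Lambda\tau$ complexes $\kappa[-i]$ with $0\le i\le m-1$.
Hence
\begin{equation}\label{small}
\dim_\kappa\operatorname{Im}(\alpha)\ \le\ (1+o(1))\,\Lambda\,nt\,h_q.
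\end{equation}

\emph{Step 3: the image is large.}
Let $K_0$ be the $\ord$-adic completion of $\operatorname{Frac}(\kappa[[y_1,\dots,y_n]])$,
and let $K_v$ be the $v$-adic completion of $\operatorname{Frac}(S)$. By
\S\ref{rees}\,(2), the $K_0$-vector space $\prod_{v\in\Sigma}K_v$ has dimension
$e'\ge e(J)/2$. It is spanned by $S$, so it has a basis
$\omega_1,\dots,\omega_{e'}\in S$. Any two norms on it are equivalent. Hence there is a
constant $C_0$, independent of $q$, such that
\begin{equation}\label{norms}
\min_{v\in\Sigma}\frac{v(\sum_ib_i\omega_i)}{v(J)}\ \le\ \min_i\ord(b_i)+C_0
\qquad\text{for all } b_i\in K_0.
\end{equation}

Let $L:=\kappa(y_2/y_1,\dots,y_m/y_1)$ and identify the generic fiber of $\sF$ with
$L^\rho$. Sending $\sigma\in H^0(\sF(j))$ to $y_1^{j-\tau}\cdot(\sigma/y_1^j)$ defines an
injective $\kappa[y_1,\dots,y_n]$-linear map
\[
\Gamma^+:=\Gamma\otimes_P\kappa[y_1,\dots,y_n]\ \hookrightarrow\
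L[y_1,y_{m+1},\dots,y_n]^\rho
\]
that lowers degrees by $\tau$. The ring on the right lies in $\sO_v$ for each
$v\in\Sigma$, and the order of a nonzero element of it is the least degree of a monomial
that occurs in it. In particular, we get $S$-linear maps
$\Gamma\otimes_PS\to\sO_v^\rho$. By Lemma \ref{minors}\,(a), they send
$\operatorname{Ker}(\alpha)$ to vectors all of whose coordinates have valuation
$\ge q\delta(v)$.

Set $D:=(1-\epsilon)\lambda q-C_0$, and let $\sigma_1,\dots,\sigma_{e'}\in\Gamma^+$ be sums
of elements of degree $<\tau+D$, not all zero. Some coordinate of some $\sigma_i$ has order
$<D$. By \eqref{norms}, for some $v\in\Sigma$, the same coordinate of
$\sum_i\sigma_i\omega_i$ has valuation
\[
<(1-\epsilon)\lambda q\,v(J)\le q\delta(v).
\]
Thus $\alpha(\sum_i\sigma_i\omega_i)\ne0$, and
$\dim_\kappa\operatorname{Im}(\alpha)\ge e'\dim_\kappa(\Gamma^+_{<\tau+D})$. By
\eqref{hilb},
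\[
\dim_\kappa(\Gamma^+_{<\tau+D})
=\sum_{0\le j<D}\chi(\sF(\tau+j))\binom{\lceil D\rceil-1-j+k}{k}
=\Lambda\,t^{k+1}(\Theta+o(1)),
\]
where the last equality comes from viewing the sum as a Riemann sum in $x=j/t$. Comparison
with \eqref{small} finishes the proof.
\end{proof}

\section{The Grothendieck--Lefschetz theorem for Cohen--Macaulay bundles}

We now combine the two estimates.

\begin{thm}\label{main}
Let $R$ be a local complete intersection of dimension $d\ge2$ and codimension $c$, and let
$M$ be a nonfree Cohen--Macaulay bundle of rank $r$ over $R$. Then
$r\ge\exp(\sqrt d)/d^{3c+9}$. If $R$ contains a field, then even
$r\ge\exp(\sqrt d)/d^{3c+5}$.
\end{thm}

\begin{proof}
Completion preserves the hypotheses, so we assume that $R$ is complete. Since $M$ is
nonfree, $c\ge1$ and $r\ge1$.

\emph{Case 1: $R$ contains a field of characteristic $p$.}
We may assume that $\sqrt d>(3c+5)\log d$, since otherwise the asserted bound is at most
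$1$. This forces $d>4000$, so
\begin{equation}\label{c-small}
3c+5<\sqrt d/8.
\end{equation}
After a flat extension, $R=S/(f_1,\dots,f_c)$, where $S=\kappa[[x_1,\dots,x_n]]$ with
$n=d+c$ and $\kappa$ algebraically closed. We apply \S\ref{lower} to $A:=\Hom_R(F,F)$, for
a complete resolution $F$ of $M$, and with
\[
k:=2c+3,\qquad m:=n-k=d-c-3,\qquad\epsilon:=1/n.
\]
We choose the reduction $y_1,\dots,y_n$ of $J$ general enough for $y_1,\dots,y_m$ to be
$R$-regular.

Set $Q:=S/(y_1,\dots,y_m)$ and $\overline R:=Q/(f_1^q,\dots,f_c^q)$, so that
$\dim Q=2c+3$ and $\dim\overline R=c+3$. Pull $M$ back along the flat $q$-th power map of
$S$, and let $\overline M$ be the quotient of the result by $y_1,\dots,y_m$. This is a
Cohen--Macaulay bundle of rank $r$ over $\overline R$ that has finite projective dimension
over $Q$. By \S\ref{tate},
\[
H^{-i}(A_q\Lt_SQ)\cong E^{-i}(\overline M).
\]
By Lemma \ref{skoda}, the ideal $I:=(y_{m+1}^{nt},\dots,y_n^{nt})\subset Q$ kills
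$E^0(\overline M)$, and $e(I)=(nt)^ke(J)$. For $1\le i\le m$ we have $c+2+i\le n$, so
\eqref{dual} and Proposition \ref{up} give
\[
\ell(E^{-i}(\overline M))=\ell(E^{c+2+i}(\overline M))\le(8n)^c\,r^2\,(nt)^k\,e(J).
\]
Proposition \ref{low} now yields $(8n)^cn^kr^2\ge\Theta/(2n)$. We restrict the integral
$\Theta$ to $[1-3/n,1-2/n]$ and find that
\[
r^2\ \ge\ \frac{T_{m-1}(1+2u)}{2\cdot8^c\,k!\;n^{5c+8}},\qquad\text{where}\quad
u:=\frac{1-3/n}{n}.
\]

It remains to simplify this by means of \eqref{c-small}. We have $(m-1)u\le1$ and
\[
(m-1)\sqrt u\ \ge\ \frac{(n-k-1)(1-3/n)}{\sqrt n}\ \ge\ \sqrt n-\frac{k+4}{\sqrt n}\ \ge\
\sqrt d-1,
\]
so the numerator is at least $\frac12\exp(2\sqrt d-4)$ by \eqref{cheb}. Moreover,
\[
n^{5c+8}\le d^{5c+8}\exp\bigl(c(5c+8)/d\bigr)\le2d^{5c+8}\qquad\text{and}\qquad
8^ck!\le8^c(\sqrt d/8)^{2c+3}\le d^{c+2}/8^4.
\]
Since $8\exp(4)<8^4$, we conclude that $r^2\ge\exp(2\sqrt d)/d^{6c+10}$.

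\emph{Case 2: $R$ contains $\mathbb Q$.}
We use Hochster's finiteness theorem \cite[8.4.1]{BH98} in the following form. Suppose that
a finite system of polynomial equations over $\bZ$ has a solution $(x,z)$ in a regular
local ring containing a field, with $x=(x_1,\dots,x_n)$ a regular system of parameters.
Then it has such a solution in a regular local ring of prime characteristic.

Write $R=S/(f_1,\dots,f_c)$, where $S$ is a power series ring in $x_1,\dots,x_n$ over a
field and $x_1,\dots,x_d$ is a system of parameters of $R$. Let $0\to G_c\to\dots\to G_0$
be the minimal $S$-free resolution of $M$. Set $\mu:=\rk(G_0)$, and let $I_j$ be the ideal
of $j\times j$ minors of $G_1\to G_0$. For some $N$, the following hold:
\begin{enumerate}
\item[(i)] $(f)\subset(x)$ and $(x)^N\subset(f,x_1,\dots,x_d)$;
\item[(ii)] $G$ is a complex on which every $f_j$ is null-homotopic;
\item[(iii)] $I_{\mu-r+1}\subset(f)$ and $(x)^N\subset I_{\mu-r}+(f)\subset(x)$.
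\end{enumerate}
These conditions are polynomial equations in the $x_i$, the $f_j$, the matrix entries, and
finitely many auxiliary unknowns. Consider a solution in a regular local ring $S'$ of prime
characteristic. By (i), the ring $R':=S'/(f)$ is a complete intersection of dimension $d$
and codimension $\le c$. By (ii), the homology of $G$ is killed by $(f)$. As $G$ has length
$c$, the acyclicity lemma \cite[I, 1.8]{PS73} shows that it is a resolution of the
$R'$-module $M':=H_0(G)$, which is therefore maximal Cohen--Macaulay. By (iii), the module
$M'$ is locally free of rank $r$ on $U_{R'}$ and needs more than $r$ generators. Case 1
applies to it.

\emph{Case 3: $R$ contains no field.}
We may assume that $d\ge3$. Write $R=S/(f_1,\dots,f_c)$ with $S$ complete and regular. The
residue characteristic $p$ is a nonzero element of $\fm_S$. We claim that we may assume
that $p,f_1,\dots,f_c$ is a regular sequence.

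Suppose that $p,f_1,\dots,f_{j-1}$ is one. Choose an $a\in\fm_S$ that kills $E^0(M)$ and
lies in no minimal prime of $(f_1,\dots,f_c)$ or of $(p,f_1,\dots,f_{j-1})$. Each minimal
prime of the second ideal contains $f_j+a^{4s}$ for at most one $s\ge1$. Hence, for large
$s$, the sequence $p,f_1,\dots,f_{j-1},f_j+a^{4s}$ is regular. Lemma \ref{perturb}, applied
with $a^s$, lets us replace $f_j$ by $f_j+a^{4s}$ and keep a nonfree Cohen--Macaulay bundle
of rank $r$. The claim follows by induction on $j$.

Now $M/pM$ is a nonfree Cohen--Macaulay bundle of rank $r$ over $R/pR$, which is a complete
intersection of dimension $d-1$ and codimension $\le c+1$. Case 1 gives
\[
r\ \ge\ \exp(\sqrt{d-1})/(d-1)^{3c+8}\ \ge\ \exp(\sqrt d)/d^{3c+9}.\qedhere
\]
\end{proof}

For an arbitrary maximal Cohen--Macaulay module, the theorem bounds the codimension of the
nonfree locus.

\begin{cor}
Let $M$ be a maximal Cohen--Macaulay module of rank $r$ over a local complete intersection
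of codimension $c$. If an irreducible component of the nonfree locus of $M$ has codimension
$h\ge2$, then $\sqrt h\le\log r+(3c+9)\log h$.
\end{cor}

\begin{proof}
Pass to the completion, localize at the generic point of a component of the nonfree locus
that lies over the given one, and apply Theorem \ref{main}.
\end{proof}

\section{The limits of the bound}

We indicate how far Theorem \ref{main} could be improved.

\begin{pp}[The depth assumption is sharp]
Let $R$ be a local complete intersection of dimension $d\ge3$. The cokernel of the map
$R\to R^d$ given by a system of parameters has projective dimension $1$. It is therefore
nonfree of depth $d-1$, and it is locally free of rank $d-1$ on $U_R$. Thus, no superlinear
bound survives if one weakens depth $d$ to depth $d-1$.
\end{pp}

\begin{pp}[The true bound is at most exponential]
For $n\ge2$, Kn\"orrer's construction \cite{Kno87} gives a nonfree Cohen--Macaulay bundle
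of rank $2^{n-2}$ over
\[
\kappa[[u_1,v_1,\dots,u_n,v_n]]/(u_1v_1+\dots+u_nv_n),
\]
a ring of dimension $2n-1$. Reducing modulo regular sequences, we obtain examples of rank
at most $2^{(d+c-3)/2}$ for every $d\ge2$ and $c\ge1$. For fixed $c$, the logarithm of the
least possible rank thus lies between $(1-o(1))\sqrt d$ and $O(d)$. We do not know whether
a superpolynomial bound holds uniformly in $c$. Ours is $\exp((1-o(1))\sqrt d)$ as long as
$c=o(\sqrt d/\log d)$.
\end{pp}

\section{Cohen--Macaulay bundles on projective complete intersections}

We end with the global form of the theorem. It extends Horrocks' splitting criterion to
complete intersections, in a range of ranks that does not depend on their degrees.

\begin{thm}\label{global}
Let $X$ be a complete intersection of dimension $d-1\ge 1$ and codimension $c$ in a
projective space over a field. A vector bundle $\sV$ on $X$ of rank
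$<\exp(\sqrt d)/d^{3c+5}$ is a sum of line bundles $\sO_X(a)$ if and only if
\begin{equation}\label{acm}
H^i(X,\sV(j))=0\qquad\text{for all } 0<i<\dim X \text{ and } j\in\bZ.
\end{equation}
\end{thm}

\begin{proof}
Let $R$ be the homogeneous coordinate ring of $X$ and let $\fm$ be its irrelevant ideal.
The ring $R_\fm$ is a complete intersection of dimension $d$ and codimension $\le c$. The
graded module $M:=\bigoplus_{j\in\bZ}H^0(X,\sV(j))$ is finite, has depth $\ge2$ at $\fm$,
and is locally free of rank $\rk(\sV)$ away from $\fm$. Moreover,
\[
H^{i+1}_\fm(M)\cong\bigoplus_{j\in\bZ}H^i(X,\sV(j))\qquad\text{for } i\ge1.
\]
Hence \eqref{acm} holds if and only if $M_\fm$ is maximal Cohen--Macaulay, which is the
case when $\sV$ is a sum of twists of $\sO_X$. Conversely, if \eqref{acm} holds, then
$M_\fm$ is free by Theorem \ref{main}. A minimal homogeneous generating set of $M$ is then
a basis, and it provides the splitting of $\sV$.
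\end{proof}

\begin{thebibliography}{MMRS25}

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un, and T. Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem[BEK99]{BEK99} P. Borwein, T. Erd\'elyi, and G. K\'os, \emph{Littlewood-type
problems on $[0,1]$}, Proc. London Math. Soc. 79 (1999), 22--46.

\bibitem[BGS87]{BGS87} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer,
\emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987),
165--182.

\bibitem[BH98]{BH98} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised
edition, Cambridge University Press, 1998.

\bibitem[Bha18]{Bha18} B. Bhatt, \emph{On the direct summand conjecture and its derived
variant}, Invent. Math. 212 (2018), 297--317.

\bibitem[BR10]{BR10} J. Biswas and G. V. Ravindra, \emph{Arithmetically Cohen--Macaulay
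bundles on complete intersection varieties of sufficiently high multidegree},
arXiv:1005.3988.

\bibitem[Bru81]{Bru81} W. Bruns, \emph{The Eisenbud--Evans generalized principal ideal
theorem and determinantal ideals}, Proc. Amer. Math. Soc. 83 (1981), 19--24.

\bibitem[Buc21]{Buc21} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate
cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

\bibitem[BW24]{BW24} M. K. Brown and M. E. Walker, \emph{Ranks of matrix factorizations
and sheaf cohomology}, arXiv:2412.01060.

\bibitem[\v{C}es20]{Ces20} K. \v{C}esnavi\v{c}ius, \emph{Grothendieck--Lefschetz for vector
bundles}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020), arXiv:1802.08203.

\bibitem[Elk73]{Elk73} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un
anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

\bibitem[Erm21]{Erm21} D. Erman, \emph{Matrix factorizations of generic polynomials},
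arXiv:2112.08864.

\bibitem[ES09]{ES09} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules
and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009), 859--888.

\bibitem[HS06]{HS06} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and
modules}, Cambridge University Press, 2006.

\bibitem[Ill71]{Ill71} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture
Notes in Math. 239, Springer, 1971.

\bibitem[IMW22]{IMW22} S. B. Iyengar, L. Ma, and M. E. Walker, \emph{Lim Ulrich sequences
and Boij--S\"oderberg cones}, arXiv:2209.03498.

\bibitem[Kn\"o87]{Kno87} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface
singularities I}, Invent. Math. 88 (1987), 153--164.

\bibitem[Lec60]{Lec60} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4
(1960), 63--86.

\bibitem[MMRS25]{MMRS25} L. Ma, P. M. McDonald, Rebecca R.G., and K. Schwede, \emph{The
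Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in
excellent rings}, arXiv:2510.11540.

\bibitem[PS73]{PS73} C. Peskine and L. Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.

\bibitem[Ree61]{Ree61} D. Rees, \emph{Degree functions in local rings}, Proc. Cambridge
Philos. Soc. 57 (1961), 1--7.

\bibitem[RT22]{RT22} G. V. Ravindra and A. Tripathi, \emph{On the base case of a conjecture
on ACM bundles over hypersurfaces}, Geom. Dedicata 216 (2022).

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux}, Documents Math\'ematiques 4, Soc. Math.
France, 2005.

\bibitem[Tri17]{Tri17} A. Tripathi, \emph{Rank 3 arithmetically Cohen--Macaulay bundles on
hypersurfaces}, arXiv:1506.03165.

\bibitem[Van26]{Van26} K. VandeBogert, \emph{Carlsson's conjecture and the generalized
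total rank conjecture in characteristic two}, arXiv:2607.22844.

\bibitem[Wal17]{Wal17} M. E. Walker, \emph{Total Betti numbers of modules of finite
projective dimension}, Ann. of Math. 186 (2017), 641--646.

\bibitem[Yos90]{Yos90} Y. Yoshino, \emph{Cohen--Macaulay modules over Cohen--Macaulay
rings}, Cambridge University Press, 1990.

\bibitem[Zol17]{Zol17} L. Zoller, \emph{New bounds on the toral rank with application to
cohomologically symplectic spaces}, arXiv:1711.02901.

\end{thebibliography}

\end{document}
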